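# Einstein Metrics with Cone Singularities along Minimal Submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from a closed Einstein manifold and an embedded minimal submanifold of codimension two, both non-degenerate, this article constructs Einstein metrics with a cone singularity of any angle near $2\pi$ along the submanifold. No Kähler structure, symmetry or curvature sign is assumed, and minimality is shown to be necessary. The gauge-fixed equations meet an infinite-dimensional obstruction. Following Parker's treatment of $\mathbb Z_2$-harmonic spinors, we cancel it by moving the singular set with tangentially smoothed diffeomorphisms. Applications include Einstein metrics on $S^4$ that are singular along surfaces of every genus.

## 1. Introduction

One of the most productive ways to deform a rigid Einstein metric is to allow a cone singularity in codimension two and vary its angle. In dimension three this leads to the theory of hyperbolic cone-manifolds [HK]. In complex geometry it leads to Kähler–Einstein metrics with cone singularities along a divisor [Don12, Bre, JMR]. Both theories rest on a reduction of the Einstein equations, to a holonomy representation in the first case and to a scalar equation in the second.

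A general Einstein metric has no such reduction, and the first question is along which submanifolds a cone angle can be opened at all. A formal answer is known in physics: as the angle tends to $2\pi$, the Einstein equations force the singular set to be minimal [LM, DL]. The Lewkowycz–Maldacena derivation of the holographic entropy formula [LM] and Dong's area law [Dong] assume the converse, that the minimal submanifold is the limit of a family of Einstein cone metrics.

This article proves that converse on closed manifolds, under the natural non-degeneracy conditions. It also proves the necessity of minimality and the area law.

### 1.1. Edge-Cone Metrics

Throughout, $(M,g_0)$ is a closed connected manifold of dimension $n\ge3$ with $\mathrm{Ric}(g_0)=\lambda g_0$. The submanifold $\Sigma\subset M$ is closed, embedded and of codimension two, with normal bundle $N$. Near $\Sigma$ we use coordinates $t$ along $\Sigma$ and polar coordinates $(r,\theta)$ across it. A tensor belongs to $\mathcal A^\mu$ if its components in the frame $dt,dr,r\,d\theta$ are $O(r^\mu)$, together with all their derivatives by $\partial_t,\partial_\theta,r\partial_r$.

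**Definition 1.1.** A smooth metric on $M\setminus\Sigma$ is an **edge-cone metric** of angle $2\pi\beta$ and order $\mu$ if, after pulling back by a $C^1$ diffeomorphism of $M$ that fixes $\Sigma$ and is smooth off $\Sigma$, it has the form
$$dr^2+\beta^2r^2(d\theta+\alpha)^2+\gamma+h,\qquad h\in\mathcal A^\mu,\tag{1.1}$$
in a tubular neighborhood. Here $\gamma$ is a smooth metric on $\Sigma$ and $d\theta+\alpha$ is a smooth connection form.

For $\mu>1$ these are the metrics of Atiyah–LeBrun [AL], who found topological obstructions to their being Einstein in dimension four. Outside the Kähler setting and dimension three, the existence results we know of are of two kinds. Some use a continuous symmetry, such as the explicit families in [AL] and the recent constructions with $T^2$-symmetry [Ozu, BL]. The others glue along totally geodesic submanifolds of hyperbolic manifolds with very wide tubular neighborhoods [FP, HJ].

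At the linear level, Montcouquiol [Mon] constructed infinitesimal Einstein deformations that change the angles of a hyperbolic cone-manifold, provided the angles are less than $\pi$. He asked whether they can be integrated. See [Maz] for a survey of related problems.

### 1.2. The Deformation Problem

Set
$$\mathrm{Ein}(g)=\mathrm{Ric}(g)-\tfrac12R(g)\,g+\tfrac{n-2}2\lambda\,g,$$
which vanishes exactly when $\mathrm{Ric}(g)=\lambda g$. The usual approach, going back to DeTurck [DeT], is to solve an elliptic equation $\mathrm{Ein}(\mathbf g)=\frac12L_W\mathbf g$ in which the vector field $W$ is a gauge condition. One then deduces $W=0$ from the Bianchi identity. For a cone metric the second step fails. The field $W$ satisfies an elliptic equation only away from $\Sigma$, and its singular part along $\Sigma$ is an infinite-dimensional obstruction.

We remove this obstruction with two ideas from Parker's gluing theorem for $\mathbb Z_2$-harmonic spinors [Par24].

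The first is to treat the position of the singular set as an unknown, whose variations pair with the obstruction. This idea also appears in [Tak, Don21, Par23, MP] and, in another form, in [PR]. In our problem the pairing is $\beta-1$ times the Jacobi operator of $\Sigma$, to leading order.

The second is the *tangential smoothing gauge*. A displacement of $\Sigma$ is extended to $M$ by smoothing it at scale $r$ at distance $r$ from $\Sigma$, which prevents a loss of derivatives. Regularizing diffeomorphisms of this type are also familiar in free boundary problems [Lan]. Nash–Moser theory has recently been removed from the deformation theory of $\mathbb Z_2$-harmonic 1-forms as well [Ban].

The additional ingredients here are an algebraic way of inserting a cone into a Hölder metric, and two flux identities across $\Sigma$. Together they reduce the linear analysis to smooth elliptic operators on $M$ and $\Sigma$.

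### 1.3. Main Results

Let $G$ be a compact group of isometries of $g_0$ preserving $\Sigma$. The trivial group is allowed and is the main case. Write $\mathrm{Ein}'_g$ for the linearization of $\mathrm{Ein}$ at $g$. When $\Sigma$ is minimal, $J$ denotes its Jacobi operator, so that $\int_\Sigma\langle J\xi,\xi\rangle$ is the second variation of area.

**Definition 1.2.** The pair $(g_0,\Sigma)$, with $\Sigma$ minimal, is **non-degenerate** if it satisfies the following.

1. *Rigid metric:* every smooth $G$-invariant symmetric tensor $h$ with $\mathrm{Ein}'_{g_0}h=0$ and $\operatorname{div}h=0$ vanishes.
2. *Rigid submanifold:* every $G$-invariant solution of $J\xi=0$ is the normal part of a Killing field of $g_0$.

The first condition says that $\lambda\neq0$ and that $g_0$ has no invariant infinitesimal Einstein deformations.

Section 2 defines a Banach space $\mathcal X$ of Hölder continuous tensors on $M$. It also defines an operation $\mathcal C_\varepsilon$ that inserts a cone of angle $2\pi(1+\varepsilon)$ into a metric in $\mathcal X$, with $\mathcal C_0$ the identity.

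**Theorem 1.3.** *Suppose that $\Sigma$ is minimal and $(g_0,\Sigma)$ is non-degenerate. Then there are $\varepsilon_0>0$ and $G$-invariant metrics $\mathbf g_\beta$ on $M\setminus\Sigma$, for $|\beta-1|<\varepsilon_0$, with the following properties.*

*(A) $\mathrm{Ric}(\mathbf g_\beta)=\lambda\mathbf g_\beta$.*

*(B) $\mathbf g_\beta$ is an edge-cone metric of angle $2\pi\beta$ and of order $\mu$ for every $\mu<1/\beta$.*

*(C) $\mathbf g_\beta=\mathcal C_{\beta-1}(g_\beta)$ for a smooth path $g_\beta$ in $\mathcal X$ that equals $g_0$ at $\beta=1$. In particular $|\mathbf g_\beta-g_0|\le C|\beta-1|$ everywhere.*

*(D) The volume satisfies*
$$\lambda\,\frac{d}{d\beta}\mathrm{Vol}(M,\mathbf g_\beta)=2\pi\,\mathrm{Area}(\Sigma,\mathbf g_\beta).$$

Thus for $\beta<1$ the metrics are Einstein edge-cone metrics in the sense of [AL]. Part (D) is the area law of [LM, Dong]. The converse requires no non-degeneracy.

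**Theorem 1.4.** *Suppose that $\varepsilon_j\to0$ with $\varepsilon_j\ne0$, that $g_j\to g_0$ in $\mathcal X$, and that $\mathrm{Ein}(\mathcal C_{\varepsilon_j}(g_j))=0$ on $M\setminus\Sigma$. Then $\Sigma$ is minimal for $g_0$.*

### 1.4. Examples

**Corollary 1.5.** *Theorem 1.3 applies whenever $g_0$ has negative sectional curvature and $\Sigma$ is totally geodesic. Moreover, a closed hyperbolic orbifold whose singular locus is a codimension-two submanifold with angle $2\pi/k$ carries Einstein cone metrics of all angles near $2\pi/k$.*

No condition is placed on the width of a tube around $\Sigma$. The second statement is a nonlinear counterpart of Montcouquiol's result at the orbifold angles.

**Corollary 1.6.** *For every genus, $S^4$ carries positive Einstein edge-cone metrics of all angles near $2\pi$ along an unknotted surface of that genus. For $p,q\geq1$, the same holds for $S^{p+q+2}$ along $S^p\times S^q$.*

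In genus at least two no circle acts effectively on $(S^4,\Sigma)$, so these metrics cannot be found by symmetry reduction.

**Remark 1.7.** We do not prove uniqueness of $\mathbf g_\beta$ modulo diffeomorphisms, and we do not continue the family to angles far from $2\pi$. The asymptotically hyperbolic setting of [LM], where $\Sigma$ reaches infinity, is not treated.

### 1.5. Outline

Section 2 sets up the function spaces and the operation $\mathcal C_\varepsilon$. Section 3 introduces the deformations of $\Sigma$, and Section 4 proves the flux identities. Section 5 solves the gauge-fixed equations for every position of the singular set. Section 6 identifies the obstruction and cancels it. Section 7 proves regularity along $\Sigma$, and Section 8 completes the proofs.

## 2. Cone Metrics of Hölder Regularity

This section describes cone metrics in terms of Banach spaces that do not depend on the angle.

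### 2.1. Weighted Spaces

Fix $\delta=\frac34$ and let $r=\operatorname{dist}(\cdot,\Sigma)$. Identify a thin tube $\{r<r_0\}$ with a disc bundle in $N$ by the normal exponential map. Coordinates on $\Sigma$ and an orthonormal frame of $N$ give Fermi coordinates $(t,x)$, with $x=r(\cos\theta,\sin\theta)$. Fix a cutoff $\chi(r)$ equal to $1$ for $r\le r_0/4$ and to $0$ for $r\ge r_0/2$.

Norms, derivatives and integrals refer to $g_0$ unless another metric is indicated. Integrals are over $M\setminus\Sigma$ unless another domain is indicated. Note that $r^{-a}$ is integrable exactly when $a<2$.

Let $B_p$ be the ball of radius $c\,r(p)$ about $p$, for a small fixed $c$. Denote by $C^k_\nu$ the space of tensors on $M\setminus\Sigma$ with finite norm
$$\sup_p\ r(p)^{-\nu}\|u\|_{C^{k,1/2}(B_p)}.$$
Here components are taken in a fixed atlas of $M$, and derivatives and Hölder quotients are rescaled by $r(p)$. We use
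$$\mathcal X=\{h\in L^\infty:\nabla h\in C^2_{\delta-1}\},\qquad \mathcal W=C^2_{\delta-1},\qquad\mathcal Y=C^1_{\delta-2}.$$
The space $\mathcal W$ consists of vector fields. The spaces $\mathcal X$ and $\mathcal Y$ consist of symmetric 2-tensors, unless the context indicates another type.

Two points at distance $d$ can be joined by moving radially out to $r\ge d$ and then across. Integrating $\nabla h$ along such paths shows that $\mathcal X\subset C^\delta(M)$. Products and compositions with smooth functions define smooth maps on $\mathcal X$ and on $C^k_0$, and $C^k_\nu$ is a module over $C^k_0$.

For smooth vector fields on $M$ we also use the norm
$$\|V\|_{\mathcal V}=\int r^{\delta-2}|\nabla V|+r^{2\delta-3}|V|,$$
which is finite because $\delta>\frac12$. Integration along rays gives, for smooth $f$ in a Fermi chart, the Hardy inequality
$$\int r^{\delta-3}|f(t,x)-f(t,0)|\le C\int r^{\delta-2}|\partial f|.\tag{2.1}$$

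**Lemma 2.1.** *Let $D$ be a formally self-adjoint elliptic operator of order two with smooth coefficients on $M$. Let $\Pi$ be the $L^2$ projection to its kernel and $\Gamma$ its Green operator.*

*(A) $D+\Pi:\mathcal X\to\mathcal Y$ is an isomorphism.*

*(B) If $D$ acts on vector fields, then $\|\Gamma f\|_{\mathcal V}\le C\int r^{\delta-1}|f|$ for smooth $f$.*

*Proof.* The operator $\Gamma$ is pseudodifferential of order $-2$, and $n\geq3$. Its kernel therefore satisfies $|\nabla^j\Gamma(p,q)|\le Cd(p,q)^{2-n-j}$.

For $0\le a<2$ we have $\int_{B(p,s)}r^{-a}\le Cs^{n-a}$. Sum this over dyadic shells about $p$, using $r\sim r(p)$ on $B_p$ for the second estimate below. This gives
$$\int d(p,q)^{2-n}r(q)^{-a}\,dq\le C,\qquad\int d(p,q)^{1-n}r(q)^{\delta-2}\,dq\le Cr(p)^{\delta-1}.\tag{2.2}$$
Part (B) follows by Fubini's theorem, with $a=3-2\delta$.

For $h\in\mathcal X$, the boundary terms on $\{r=\rho\}$ that arise in computing its first two distributional derivatives are $O(\rho^\delta)$. So $h\in W^{2,1}(M)$, and $(D+\Pi)h=0$ off $\Sigma$ implies $h=0$.

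Given $f\in\mathcal Y$, set $h=\Gamma f+\Pi f$. By (2.2), $|h|+r^{1-\delta}|\nabla h|\le C\|f\|_{\mathcal Y}$. Rescaled Schauder estimates on $B_p$, applied to $h-h(p)$, bound $\|h\|_{\mathcal X}$. ∎

### 2.2. Inserting a Cone

Let $\omega=r(d\theta+\alpha_0)$, where $d\theta+\alpha_0$ is the connection form of $N$. It is globally defined on the punctured tube up to sign.

**Definition 2.2.** For a metric $g\in\mathcal X$ and $\beta=1+\varepsilon$ near $1$, set
$$\mathcal C_\varepsilon(g)=g+(\beta^2-1)\,\chi\,\frac{\omega\otimes\omega}{|\omega|_g^2},\qquad k_g=\partial_\varepsilon\big|_{\varepsilon=0}\mathcal C_\varepsilon(g)=2\chi\,\frac{\omega\otimes\omega}{|\omega|_g^2}.$$

We write $\mathbf g=\mathcal C_\varepsilon(g)$. The **frozen model** at a point of $\Sigma$ is the same formula on $\mathbb R^{n-2}\times\mathbb R^2$, with $g$ replaced by its value at that point, $\chi=1$ and $\omega=r\,d\theta$.

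A linear map preserving $\mathbb R^{n-2}$ multiplies $x^1dx^2-x^2dx^1$ by a constant. It therefore commutes with the frozen operation. One such map makes $g$ Euclidean, so every frozen model is linearly equivalent to the flat cone
$$dt^2+dr^2+\beta^2r^2d\theta^2.\tag{2.3}$$

**Lemma 2.3.** *The following hold for $(\varepsilon,g)$ near $(0,g_0)$ in $\mathbb R\times\mathcal X$.*

*(A) The maps $(\varepsilon,g)\mapsto\mathbf g\in C^3_0$ and $(\varepsilon,g)\mapsto\mathrm{Ein}(\mathbf g)\in\mathcal Y$ are smooth.*

*(B) Let $V$ be a vector field, with $x$-components $V^x$ in a Fermi chart. Then*
$$|L_V(\mathbf g-g_0)|\le C\big(|\varepsilon|+\|g-g_0\|_{\mathcal X}\big)\big(|\nabla V|+r^{\delta-1}|V|+r^{-1}|V^x|\big).$$

*Proof.* In a chart, $\mathbf g=g+\varepsilon\,\mathcal G(\varepsilon,t,r,\theta,g)$, where $\mathcal G$ is smooth up to $r=0$. This gives the first assertion of (A). It also gives (B), since $|V\theta|\le|V^x|/r$.

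By the chain rule,
$$\mathrm{Ein}(\mathbf g)=r^{-2}A_0+r^{-1}A_1(\partial g)+A_2(\partial g,\partial g)+A_3(\partial^2g),\tag{2.4}$$
with $A_i$ smooth in $(\varepsilon,t,r,\theta,g)$. The value of $A_0$ at $r=0$ is $r^2(\mathrm{Ric}-\frac12R\,\mathbf g)$ of the frozen model. This vanishes because (2.3) is flat. Hence $A_0/r$ is smooth, and each term of (2.4) is a smooth map into $\mathcal Y$. ∎

## 3. Deformations of the Singular Set

This section extends a displacement $\eta\in C^{1,\delta}(\Sigma;N)$ to a diffeomorphism that preserves the regularity class $\mathcal X$. The construction is the tangential smoothing gauge of [Par24], with a mollifier in place of a Fourier cutoff.

Choose a smooth radial function $\varphi$ on $\mathbb R^{n-2}$ with integral $1$ and support in the unit ball. For $y\in\Sigma$ and $x\in N_y$, with $r=|x|$, define
$$\mathcal S\eta(y,x)=\chi(r)\int_{T_y\Sigma}\varphi(\sigma)\,\mathcal P\,\eta(\exp_y(r\sigma))\,d\sigma\ \in N_y.$$
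Here $\exp$ is the exponential map of $\Sigma$, and $\mathcal P$ is parallel transport in $N$ back along the geodesic. We regard $\mathcal S\eta$ as a vertical vector field on the tube, extended by zero. It restricts to $\eta$ on $\Sigma$.

The estimates below use only two further properties.

**(S1)** In a chart, $\mathcal S\eta(t,x)=\int m(t,r,\sigma)\,\eta(t+r\sigma)\,d\sigma$. The kernel $m$ is smooth up to $r=0$ and compactly supported in $\sigma$.

**(S2)** $\mathcal S$ maps smooth sections continuously to smooth vector fields on $M$.

The first is a change of variables. The second holds because the integral defining $\mathcal S\eta$ is then a smooth even function of $r$, hence a smooth function of $r^2$.

Let $\mathcal Z$ be the Zygmund space $C_*^{\delta-1}(\Sigma;N)$. It contains $C^\delta$ sections and their first derivatives. If $\Pi_J$ is the $L^2$ projection to $\ker J$, then
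$$cJ+\Pi_J:C^{1,\delta}(\Sigma;N)\to\mathcal Z\quad\text{is an isomorphism for }c\neq0.\tag{3.1}$$
This is the standard Schauder theory in Zygmund spaces [Tay, Ch. 13, §8]. Write $V^\perp$ for the normal part of $V|_\Sigma$.

**Lemma 3.1.** *The operator $\mathcal S$ obeys the following estimates.*

*(A) $\|\mathcal S\eta\|_{\mathcal X}+\|\nabla\mathcal S\eta\|_{\mathcal X}\le C\|\eta\|_{C^{1,\delta}}$.*

*(B) If $F$ is a tensor with $|F|\le r^{\delta-2}$, then $v\mapsto\int\langle F,L_{\mathcal Sv}g_0\rangle$ is an element of $\mathcal Z$ of norm at most $C$.*

*(C) For smooth $V$, $\ \|V^\perp\|_{L^1(\Sigma)}+\|\mathcal S(V^\perp)\|_{\mathcal V}\le C\|V\|_{\mathcal V}$.*

*Proof.* By a partition of unity we may work in one chart. As an operator in $t'=t+r\sigma$, $\mathcal S$ has kernel $r^{2-n}m(t,r,(t'-t)/r)$. Each derivative of this kernel costs a factor $r^{-1}$.

(A) At a point over $t_0$, write $\eta=\eta_0+\eta_1$, where $\eta_0$ is the first-order Taylor polynomial at $t_0$. All derivatives of $\mathcal S\eta_0$ are bounded, by (S2). Since $|\eta_1|\le C|t-t_0|^{1+\delta}$, we have $|\nabla^j\mathcal S\eta_1|\le C_jr^{1+\delta-j}$ for every $j$.

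(B) Differentiate (S1) under the integral sign. This expresses $L_{\mathcal Sv}g_0$, with bounded coefficients, through operators of the form (S1) applied to $v$ and to $\partial v$. The functional is therefore $\int_\Sigma\langle f_1,\partial v\rangle+\langle f_0,v\rangle$, where each $f_i$ is a sum of terms
$$\int r^{2-n}\,\tilde m\big(t,r,\tfrac{t'-t}r\big)\tilde F(t,x)\,dt\,dx,\qquad|\tilde F|\le Cr^{\delta-2}.$$
The region $r\sim2^{-j}$ contributes a function of $t'$ of size $O(2^{-j\delta})$, with gradient $O(2^{j(1-\delta)})$. The sum over $j$ is bounded in $C^\delta$.

(C) Put $v(t)=V^x(t,0)$, and let $\|\cdot\|_1$ be the $L^1$ norm in $t$. Subtract the constant $v(t)$ from $v$ and use (S1) and (S2). This gives
$$\|\nabla\mathcal Sv(\cdot,x)\|_1\le C\|v\|_1+Cr^{-1}\sup_{|\tau|\le Cr}\|v(\cdot+\tau)-v\|_1 .$$
Comparing $v$ with $V^x(\cdot,x)$ gives
$$\|v(\cdot+\tau)-v\|_1\le2\|V^x(\cdot,x)-v\|_1+|\tau|\,\|\partial V(\cdot,x)\|_1,$$
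$$\|v\|_1\le\|V^x(\cdot,x)\|_1+\|V^x(\cdot,x)-v\|_1 .$$
Multiply by $r^{\delta-2}$, integrate in $x$ and apply (2.1). The zeroth-order part of the norm is controlled by $\|\mathcal Sv(\cdot,x)\|_1\le C\|v\|_1$. ∎

For small $\eta\in C^{1,\delta}(\Sigma;N)$ set
$$F_\eta(y,x)=(y,x+\mathcal S\eta(y,x)),\qquad g_\eta=F_\eta^*g_0,\qquad\Sigma_\eta=F_\eta(\Sigma).$$
By Lemma 3.1(A), $F_\eta$ is a $C^1$ diffeomorphism of $M$ that is smooth off $\Sigma$. For any smooth tensor $u$, the map $\eta\mapsto F_\eta^*u$ is smooth into $\mathcal X$. In particular $g_\eta\in\mathcal X$ depends smoothly on $\eta$, and $\mathrm{Ein}(g_\eta)=0$. The submanifold $\Sigma_\eta$ is the normal graph of $\eta$.

## 4. Flux Identities

The tensor $\mathrm{Ein}(\mathbf g)$ is divergence-free on $M\setminus\Sigma$. This section computes its flux into $\Sigma$, exactly in the tangential directions and to first order in $\varepsilon$ in general.

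**Proposition 4.1.** *Let $(\varepsilon,g)$ be near $(0,g_0)$ and let $V$ be a smooth vector field on $M$. If $\varepsilon=0$, or if $V$ is tangent to $\Sigma$, then*
$$\int\langle\mathrm{Ein}(\mathbf g),L_V\mathbf g\rangle_{\mathbf g}\,d\mathrm{vol}_{\mathbf g}=0.$$

*Proof.* In either case $|L_V\mathbf g|\le Cr^{\delta-1}$, so the integrand is $O(r^{2\delta-3})$, which is integrable.

Mollify $g$ at a scale $s$. The result is a smooth metric that satisfies $|\nabla^jg|\le Cr^{\delta-j}$ for $j=1,2$, uniformly in $s$. Where $r\ge2s$ this bound is inherited from $g$. Where $r\le 2s$ it follows from the bound $Cs^{\delta-j}$ for the mollification of a $C^\delta$ function. The mollifications converge in $C^2_{loc}(M\setminus\Sigma)$. By (2.4) and dominated convergence, we may therefore assume that $g$ is smooth on $M$. The case $\varepsilon=0$ is then the Bianchi identity.

Now let $V$ be tangent to $\Sigma$, and put $v=V|_\Sigma$. Let $(t,\rho,\vartheta)$ be Fermi polar coordinates for $g$, and let $\gamma=g|_{T\Sigma}$. The two systems of polar coordinates are smooth functions of each other up to $\rho=0$. By (2.3),
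$$\mathbf g=d\rho^2+\beta^2\rho^2d\vartheta^2+\gamma+\rho\,q,\tag{4.1}$$
where $q$ has components smooth in $(t,\rho,\vartheta)$ in the frame $dt,d\rho,\rho\,d\vartheta$.

By the divergence theorem, it suffices to show that $\int_{S_\rho}\mathrm{Ein}(\mathbf g)(\nu,V)\to0$. Here $S_\rho$ is the level set of $\rho$, with unit normal $\nu$. By (2.4), $\mathrm{Ein}(\mathbf g)=O(\rho^{-1})$. We may thus replace $V$ by the horizontal lift $V'$ of $v$, which is tangent to $S_\rho$ and differs from $V$ by $O(\rho)$.

Let $\mathrm{II}$ and $\gamma_\rho$ be the second fundamental form and the induced metric of $S_\rho$. The Codazzi equation and integration by parts on $S_\rho$ give
$$\int_{S_\rho}\mathrm{Ein}(\mathbf g)(\nu,V')=\pm\tfrac12\int_{S_\rho}\big\langle\mathrm{II}-(\operatorname{tr}\mathrm{II})\gamma_\rho,\ L_{V'}\gamma_\rho\big\rangle .$$
By (4.1), $\mathrm{II}=\rho^{-1}(\beta\rho\,d\vartheta)^2+O(1)$. The first factor is therefore $-\rho^{-1}\gamma+O(1)$, and the second is $L_v\gamma+O(\rho)$. The area element is $(1+O(\rho))\beta\rho\,d\vartheta\,d\mathrm{vol}_\gamma$. The integral thus tends to $\mp2\pi\beta\int_\Sigma\operatorname{div}_\gamma v=0$. ∎

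**Proposition 4.2.** *Let $g,u\in\mathcal X$ be smooth on $M\setminus\Sigma$, with $g$ near $g_0$. Suppose that $\mathrm{Ein}(g)=0$ and $\mathrm{Ein}'_gu=0$ there. Then for every $h\in\mathcal X$,*
$$\int\langle\mathrm{Ein}'_g(h+k_g),u\rangle_g\,d\mathrm{vol}_g=-2\pi\int_\Sigma\operatorname{tr}_\Sigma u\ d\mathrm{vol}_{g|_{T\Sigma}},$$
*where $\operatorname{tr}_\Sigma$ is the $g$-trace over $T\Sigma$.*

*Proof.* By Lemma 2.3, $\mathrm{Ein}'_g(h+k_g)\in\mathcal Y$, so the integral converges. Let $\psi$ be a smooth function of $r/\rho$ that vanishes for $r\le\rho$ and equals $1$ for $r\geq2\rho$. Since $g$ is Einstein, $\mathrm{Ein}'_g$ is formally self-adjoint. The left side is therefore the limit as $\rho\to0$ of
$$\int\langle h+k_g,\mathrm{Ein}'_g(\psi u)\rangle_g\,d\mathrm{vol}_g .$$

Because $\mathrm{Ein}'_gu=0$, the integrand is supported where $r\sim\rho$, a region of volume $O(\rho^2)$. It consists of a term linear in $\nabla^2\psi$ and a term of size $|\nabla\psi||\nabla u|=O(\rho^{\delta-2})$. In the first term, replace $g,h,u$ by their values on $\Sigma$, replace $\omega$ by $r\,d\theta$, and replace $\nabla^2\psi$ by the coordinate Hessian. Each replacement changes the integrand by $O(\rho^{\delta-2})$. The limit is thus the integral over $\Sigma$ of the corresponding quantity, per unit area, in the frozen model.

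In that model choose linear coordinates as in (2.3), with $\beta=1$. Then $\psi$ is a function of $x$ alone, equal to $0$ near the origin and to $1$ outside a compact set. The term involving the constant tensor $h$ integrates to zero.

For a $t$-independent tensor $w$ with only normal components, the flat linearization is
$$\mathrm{Ein}'w=\tfrac12\big(\partial_1^2w_{22}+\partial_2^2w_{11}-2\partial_1\partial_2w_{12}\big)\,dt^2 .$$
The symbol is symmetric and $k=2(r\,d\theta)^2$, so
$$\langle k,\mathrm{Ein}'(\psi u)\rangle=\tfrac12\big(k_{22}\partial_1^2\psi+k_{11}\partial_2^2\psi-2k_{12}\partial_1\partial_2\psi\big)\operatorname{tr}_\Sigma u=(\partial_r^2\psi)\operatorname{tr}_\Sigma u .$$
Finally, $\int\partial_r^2\psi\ r\,dr\,d\theta=-2\pi$. ∎

## 5. The Universal Einstein Equations

This section solves the gauge-fixed equations for every small angle defect and every small displacement. From here through Section 7, the hypotheses of Theorem 1.3 are in force.

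Placing the cone along $\Sigma_\eta$, in the gauge determined by $g_0$, is the same as placing it along $\Sigma$ in the gauge determined by $g_\eta$. We use the second description.

**Definition 5.1.** For $(\varepsilon,\eta,g)$ near $(0,0,g_0)$, let $W$ be the vector field that is $g_\eta$-dual to $\operatorname{div}_{g_\eta}g$. The **universal Einstein operator** is
$$\mathbb E(\varepsilon,\eta,g)=\mathrm{Ein}(\mathbf g)-\tfrac12L_W\mathbf g .$$

Note that $W$ is formed from $g$ and not from $\mathbf g$. By Lemmas 2.3 and 3.1, $W\in\mathcal W$ and $\mathbb E\in\mathcal Y$ are smooth functions of $(\varepsilon,\eta,g)$.

The derivative of $\mathbb E$ in $g$ at $(0,0,g_0)$ is the formally self-adjoint operator
$$Ph=\mathrm{Ein}'_{g_0}h-\tfrac12L_{(\operatorname{div}h)^\sharp}\,g_0 .$$
At a unit covector $\zeta$, the symbol of the first term is $h\mapsto\frac12\big(h^\top-(\operatorname{tr}h^\top)g_0^\top\big)$, where $\top$ is restriction to $\zeta^\perp$. This is invertible on $S^2\zeta^\perp$ because $n\ge3$. The symbol of the second term vanishes on $S^2\zeta^\perp$ and is positive on its complement. So $P$ is elliptic.

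If $Ph=0$, take the divergence and pair with $\operatorname{div}h$. This shows that the two terms of $Ph$ vanish separately. Then $(\operatorname{div}h)^\sharp$ is a Killing field, and a divergence is $L^2$-orthogonal to Killing fields. Hence
$$\mathcal K:=\ker P=\{h:\mathrm{Ein}'_{g_0}h=0,\ \operatorname{div}h=0\}.$$
By Definition 1.2, $\mathcal K$ has no non-zero $G$-invariant element. Let $\Pi$ be the $L^2$ projection to $\mathcal K$.

**Proposition 5.2.** *For small $(\varepsilon,\eta)\in\mathbb R\times C^{1,\delta}(\Sigma;N)$, the equation*
$$(1-\Pi)\,\mathbb E(\varepsilon,\eta,g)+\Pi(g-g_\eta)=0\tag{5.1}$$
*has a unique solution $g(\varepsilon,\eta)$ near $g_0$ in $\mathcal X$, and it depends smoothly on $(\varepsilon,\eta)$. Let $W(\varepsilon,\eta)$ and $\kappa(\varepsilon,\eta)\in\mathcal K$ be the corresponding values of $W$ and $\mathbb E$.*

*(A) $g(0,\eta)=g_\eta$, $\ W(0,\eta)=0$ and $\kappa(0,\eta)=0$.*

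*(B) If $\eta$ is $G$-invariant, then so are $g$ and $W$, and $\kappa=0$.*

*(C) Every Killing field $K$ of $g_0$ satisfies $\big|\int\langle W,K\rangle\big|\le C\|\eta\|_{C^{1,\delta}}\|W\|_{\mathcal W}\|K\|_{C^1}$.*

*Proof.* The derivative of (5.1) in $g$ is $P+\Pi$. By Lemma 2.1(A), the implicit function theorem applies. Parts (A) and (B) follow from uniqueness, since $g_\eta$ solves (5.1) at $\varepsilon=0$ and all the constructions are $G$-equivariant.

The field $F_\eta^*K$ is bounded and is Killing for $g_\eta$. Integration by parts, with boundary term $O(\rho)$, gives $\int g_\eta(W,F_\eta^*K)\,d\mathrm{vol}_{g_\eta}=0$. This implies (C), because $g_\eta-g_0$ and $F_\eta^*K-K$ are uniformly $O(\|\eta\|_{C^{1,\delta}})$. ∎

## 6. Cancelling the Obstruction

It remains to choose $\eta$ so that $W=0$. This section shows that $W$ is controlled by a distributional section of $N$, and that varying $\eta$ changes this section by the Jacobi operator.

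### 6.1. The Obstruction

For $W\in\mathcal W$ and smooth $V$, set
$$B(W,V)=\int\langle L_Wg_0,L_Vg_0\rangle=\int\langle W,\mathcal LV\rangle,\qquad\mathcal LV=-2(\operatorname{div}L_Vg_0)^\sharp .$$
The integration by parts is valid because its boundary term is $O(\rho^\delta)$. The operator $\mathcal L$ is elliptic and self-adjoint, and its kernel consists of the Killing fields.

**Definition 6.1.** The **obstruction** of $W\in\mathcal W$ is the distribution $TW$ on $\Sigma$ given by
$$\langle TW,v\rangle=B(W,\mathcal Sv),\qquad v\in C^\infty(\Sigma;N).$$

By Lemma 3.1(B), $T:\mathcal W\to\mathcal Z$ is bounded.

**Proposition 6.2.** *Let $(\varepsilon,\eta)$ be sufficiently small, with $\eta$ $G$-invariant. If $TW(\varepsilon,\eta)\in\ker J$, then $W(\varepsilon,\eta)=0$.*

*Proof.* Write $\mathfrak e=|\varepsilon|+\|\eta\|_{C^{1,\delta}}+\|g-g_0\|_{\mathcal X}$ and $\|W\|=\|W\|_{\mathcal W}$.

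*Step 1: tangential test fields.* By Proposition 5.2(B), $\mathrm{Ein}(\mathbf g)=\frac12L_W\mathbf g$. Proposition 4.1 then gives
$$\int\langle L_W\mathbf g,L_V\mathbf g\rangle_{\mathbf g}\,d\mathrm{vol}_{\mathbf g}=0\tag{6.1}$$
for every smooth $V$ tangent to $\Sigma$.

By Lemma 2.3(B), applied to both $W$ and $V$, the integrands of (6.1) and of $B(W,V)$ differ by at most
$$C\mathfrak e\|W\|\,r^{\delta-2}\big(|\nabla V|+r^{\delta-1}|V|+r^{-1}|V^x|\big).$$
Since $V^x$ vanishes on $\Sigma$, (2.1) yields $|B(W,V)|\le C\mathfrak e\|W\|\|V\|_{\mathcal V}$ for such $V$.

*Step 2: all test fields.* For arbitrary smooth $V$, the field $V-\mathcal S(V^\perp)$ is smooth and tangent to $\Sigma$. Step 1 and Lemma 3.1(C) give
$$|B(W,V)-\langle TW,V^\perp\rangle|\le C\mathfrak e\|W\|\|V\|_{\mathcal V}.\tag{6.2}$$

The Jacobi field $TW$ is $G$-invariant. By Definition 1.2 it equals $K^\perp$ for a Killing field $K$. By finite-dimensionality we may arrange $\|K\|_{\mathcal V}\le C\|TW\|_{L^2}$. Since $B(W,K)=0$, taking $V=K$ in (6.2) shows that $\|TW\|_{L^2}\le C\mathfrak e\|W\|$. The same bound holds in $L^\infty$, because $\ker J$ is finite-dimensional. Now (6.2) and Lemma 3.1(C) give
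$$|B(W,V)|\le C\mathfrak e\|W\|\|V\|_{\mathcal V}\qquad\text{for all smooth }V.\tag{6.3}$$

*Step 3: duality.* Given $f\in C_c^\infty(M\setminus\Sigma)$, write $f=\mathcal LV+K$. Here $V=\Gamma f$ for the Green operator of $\mathcal L$, and $K$ is Killing with $\|K\|_{C^1}\le C\|f\|_{L^1}$. By (6.3), Lemma 2.1(B) and Proposition 5.2(C),
$$\Big|\int\langle W,f\rangle\Big|\le C\mathfrak e\|W\|\int r^{\delta-1}|f|.$$
Hence $\sup r^{1-\delta}|W|\le C\mathfrak e\|W\|$.

By (6.1), $W$ solves the elliptic system $\operatorname{div}_{\mathbf g}L_W\mathbf g=0$ off $\Sigma$, and $\mathbf g$ is uniformly bounded in $C^3_0$. Rescaled Schauder estimates give $\|W\|\le C\sup r^{1-\delta}|W|$. Thus $\|W\|\le C\mathfrak e\|W\|$, and $W=0$ once $\mathfrak e$ is small. ∎

### 6.2. The Deformation Operator

At $\varepsilon=0$ the obstruction vanishes for every $\eta$, so we divide by $\varepsilon$. By Proposition 5.2(A), $W=\varepsilon U$, where
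$$U(\varepsilon,\eta)=\int_0^1(\partial_\varepsilon W)(s\varepsilon,\eta)\,ds$$
is a smooth map into $\mathcal W$.

**Proposition 6.3.** *$U(0,0)=0$, and the derivative of $\eta\mapsto TU(0,\eta)$ at $\eta=0$ is $-8\pi J$.*

*Proof.* Differentiate $\mathbb E(\varepsilon,\eta,g(\varepsilon,\eta))=\kappa$ in $\varepsilon$ at $\varepsilon=0$, and denote this derivative by a dot. With $U_\eta=U(0,\eta)$, we obtain
$$\mathrm{Ein}'_{g_\eta}(\dot g+k_{g_\eta})-\tfrac12L_{U_\eta}g_\eta=\dot\kappa_\eta\in\mathcal K .$$

For a smooth vector field $V$, put $u_\eta=F_\eta^*(L_Vg_0)\in\mathcal X$. By naturality, $\mathrm{Ein}'_{g_\eta}u_\eta=0$ off $\Sigma$. Pair the equation with $u_\eta$ and apply Proposition 4.2:
$$\int\big\langle L_{U_\eta}g_\eta+2\dot\kappa_\eta,\ u_\eta\big\rangle_{g_\eta}d\mathrm{vol}_{g_\eta}=-8\pi A_V(\eta),\qquad A_V(\eta)=\int_{\Sigma_\eta}\operatorname{div}_{\Sigma_\eta}V.\tag{6.4}$$
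The quantity $A_V(\eta)$ is the first variation of the area of $\Sigma_\eta$ in $(M,g_0)$.

At $\eta=0$, minimality gives $A_V(0)=0$, and Proposition 5.2(B) gives $\dot\kappa_0=0$. So $B(U_0,V)=0$ for every $V$. This means $\mathcal LU_0=0$ as a distribution on $M$, so $U_0$ is Killing. By Proposition 5.2(C) it is also orthogonal to the Killing fields. Hence $U_0=0$.

Now differentiate (6.4) at $\eta=0$ in a direction $\xi$. Since $U_0$ and $\dot\kappa_0$ vanish, only their derivatives contribute on the left. The derivative of $\dot\kappa_\eta$ lies in $\mathcal K$, so it is divergence-free and orthogonal to $L_Vg_0$.

On the right, the derivative of $A_V$ is $\langle J\xi,V^\perp\rangle$. For smooth $\xi$ this is the second variation formula, and it extends to all $\xi$ by continuity in $C^1$. Therefore
$$B(D_\eta U(0,0)\xi,V)=-8\pi\langle J\xi,V^\perp\rangle .$$
Taking $V=\mathcal Sv$ completes the proof. ∎

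**Corollary 6.4.** *For small $\varepsilon$ there is a smooth path $\eta(\varepsilon)$ with $\eta(0)=0$ such that $g=g(\varepsilon,\eta(\varepsilon))$ is $G$-invariant and $\mathrm{Ein}(\mathcal C_\varepsilon(g))=0$ on $M\setminus\Sigma$.*

*Proof.* Consider the equation in $\mathcal Z$
$$(1-\Pi_J)\,TU(\varepsilon,\eta)+\Pi_J\eta=0.\tag{6.5}$$
By Proposition 6.3, it holds at the origin and its derivative in $\eta$ there is $-8\pi J+\Pi_J$. By (3.1), the implicit function theorem gives a unique small solution $\eta(\varepsilon)$. It is $G$-invariant by uniqueness.

Along this path $TW=\varepsilon TU\in\ker J$, so $W=0$ by Proposition 6.2. Also $\kappa=0$ by Proposition 5.2(B). ∎

Off $\Sigma$, the equation $\mathbb E=0$ is a quasilinear system for $g$ with smooth coefficients. Its symbol is uniformly close to that of $P$, so it is elliptic. The metric $g$ is therefore smooth on $M\setminus\Sigma$.

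## 7. Regularity along the Singular Set

This section puts the metrics of Corollary 6.4 in the form (1.1). We may assume $\frac23<\beta<\frac43$, so that $\delta<1/\beta<2\delta$.

### 7.1. Conormal Regularity

The first step uses the parameter trick of Angenent [Ang].

**Lemma 7.1.** *For small $\varepsilon$, there is a smooth metric $\hat g$ on $M$ with $g-\hat g\in\mathcal A^\delta$.*

*Proof.* Take finitely many Fermi charts and cutoffs $\zeta(t)$ such that the interiors of the sets $\{\zeta=1\}$ cover $\Sigma$. Consider the vector fields $\zeta\partial_{t^i}$ and $\zeta\partial_\theta$ from all the charts, together with $r\partial_r$. Cut them off radially outside $\{r\le3r_0/4\}$.

Let $\phi_s$ be the composition of their flows for small times $s=(s_1,\dots,s_l)$. On a neighborhood of the support of $\chi$, the map $\phi_s$ is a linear automorphism of $N$ that multiplies $r$ by a constant. The pullback $\phi_s^*$ acts on all our Banach spaces, with locally uniform bounds.

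Conjugate (5.1) and (6.5) by $\phi_s^*$. This replaces $g_0$, $\chi$, $\omega$, the $L^2$ pairings and the two finite-rank projections by their pullbacks. These pullbacks depend smoothly on $s$, and the leading term of $\phi_s^*\omega$ remains proportional to $r\,d\theta$.

It also replaces $\mathcal S$ by an operator $\mathcal S^s$ of the form (S1), whose kernel $m$ is smooth in $s$. Every $s$-derivative of $\mathcal S^s$ again satisfies (S1) and (S2), so the proofs of Lemma 3.1(A) and (B) apply to it. The conjugated equations are therefore jointly smooth in $s$ and the other variables.

Apply the two implicit function theorems with $s$ as an additional parameter. After shrinking the range of $\varepsilon$ once, we obtain solutions that are smooth in $s$. By local uniqueness they are the pullbacks of the original solutions. Hence $s\mapsto\phi_s^*g$ is smooth into $\mathcal X$.

Differentiating at $s=0$ shows that, where $\zeta=1$, all iterated derivatives of $g$ by $\partial_t,\partial_\theta,r\partial_r$ lie in $\mathcal X$. In particular $g|_\Sigma$ is smooth, and we let $\hat g$ be a smooth extension. An element $f$ of $\mathcal X$ satisfies $|f-f|_\Sigma|+r|\nabla f|\le Cr^\delta$. Applied to these iterated derivatives, this gives $g-\hat g\in\mathcal A^\delta$. ∎

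### 7.2. The Normal Form

**Proposition 7.2.** *$\mathbf g$ is an edge-cone metric of angle $2\pi\beta$ and of order $\mu$ for every $\mu<1/\beta$.*

*Proof.* We may take $\delta\le\mu<1/\beta$. From now on use the Fermi coordinates of $\hat g$. By Lemma 7.1 and (4.1),
$$\mathbf g=\bar g+h,\qquad\bar g=dr^2+\beta^2r^2(d\theta+\alpha)^2+\gamma,\qquad h\in\mathcal A^\delta .$$
The metric $\bar g$ has bounded curvature, because it is locally a smooth metric in the polar coordinates $(r,\beta\theta)$.

*Step 1: radial gauge.* We solve $(L_V\bar g)(\partial_r,\cdot)=-h(\partial_r,\cdot)$. Write $V=f\partial_r+Y$ with $Y$ tangent to the level sets of $r$. The equations are
$$2\partial_rf=-h(\partial_r,\partial_r),\qquad\bar g([\partial_r,Y],X)=-Xf-h(\partial_r,X)$$
for $X$ tangent to those level sets. Integrating from $r=0$ gives a solution $V\in\mathcal A^{1+\delta}$.

Cut $V$ off away from $\Sigma$, and let $\psi$ be its time-one flow. This is a $C^1$ diffeomorphism fixing $\Sigma$. It preserves the classes $\mathcal A^a$, by Gronwall's inequality in the coordinates $(t,\log r,\theta)$. Moreover $L_V$ maps $\mathcal A^a$ to $\mathcal A^{a+\delta}$.

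Taylor's formula along the flow gives $\psi^*\mathbf g-\bar g-h-L_V\bar g\in\mathcal A^{2\delta}$. So, modulo $\mathcal A^{2\delta}$,
$$\psi^*\mathbf g-\bar g=a\,e^2+2\,b_i\,e\,dt^i+c_{ij}\,dt^idt^j,\qquad e=\beta r(d\theta+\alpha),$$
with $a,b_i,c_{ij}\in\mathcal A^\delta$.

*Step 2: the equations across $\Sigma$.* Expand $\mathrm{Ric}(\psi^*\mathbf g)=\lambda\psi^*\mathbf g$ about $\bar g$. The quadratic terms lie in $\mathcal A^{2\delta-2}$. The linear terms that involve a $t$-derivative, the connection $\alpha$ or the curvature of $\bar g$ lie in $\mathcal A^{\delta-1}\subset\mathcal A^{2\delta-2}$.

What remains is the linearized Ricci operator of the flat cone on $t$-independent tensors. Put $f_i=r^{-1}\partial_r(rb_i)$. The tangential, mixed and $rr$ components of the equation say that each of
$$\big(\partial_r^2+r^{-1}\partial_r+\beta^{-2}r^{-2}\partial_\theta^2\big)c_{ij},\qquad\partial_rf_i,\quad r^{-1}\partial_\theta f_i,\qquad r^{-1}\partial_r^2(ra)+\partial_r^2\operatorname{tr}_\gamma c$$
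lies in $\mathcal A^{2\delta-2}$.

*Step 3: integration.* Expand $c_{ij}$ in Fourier modes in $\theta$. The zero mode is $O(r^{2\delta})$, by integrating twice from $r=0$. The mode $l\neq0$ satisfies an equation with operator $(r\partial_r)^2-l^2/\beta^2$ and tends to zero at $r=0$. The maximum principle, with barrier $r^\mu$, shows that it is $O(r^\mu)$. The constants decay rapidly in $l$. The same argument applies to all derivatives, so $c_{ij}\in\mathcal A^\mu$.

Since $2\delta-2>-1$, the second condition gives $f_i-f_i^0\in\mathcal A^{2\delta-1}$ for a smooth $f^0_i(t,\theta)$. The third condition shows that $f_i^0$ is independent of $\theta$. Hence $b_i-\frac12f_i^0r\in\mathcal A^{2\delta}$. The term $\frac12f^0_ir$ is absorbed by adding $f_i^0dt^i/2\beta$ to the connection $\alpha$.

Finally, $\partial_r^2(ra)\in\mathcal A^{\mu-1}$, and both $ra$ and $\partial_r(ra)$ vanish at $r=0$. So $a\in\mathcal A^\mu$. ∎

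## 8. Proofs of the Main Results

*Proof of Theorem 1.3.* With $\varepsilon=\beta-1$, set $g_\beta=g(\varepsilon,\eta(\varepsilon))$. Parts (A) and (C) follow from Corollary 6.4, and part (B) is Proposition 7.2.

For (D), let $h=\partial_\beta\mathbf g_\beta$ and $Y=\operatorname{div}h-d\operatorname{tr}h$, computed with $\mathbf g_\beta$. The scalar curvature is independent of $\beta$, so its variation formula gives $\operatorname{div}Y=\lambda\operatorname{tr}h$. Therefore $2\lambda\,\partial_\beta\mathrm{Vol}$ is minus the limit of the flux of $Y$ through $\{r=\rho\}$, directed away from $\Sigma$.

Replacing $g_\beta$ and $\partial_\beta g_\beta$ by their values on $\Sigma$ changes $Y$ by $O(r^{\delta-1})$. So the flux per unit area of $\Sigma$ can be computed in the frozen model. All frozen models are flat, so there $Y$ is divergence-free and the flux does not depend on the curve used to encircle $\Sigma$.

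In the coordinates (2.3),
$$h=2\beta r^2d\theta^2+L_X\mathbf g,$$
where $X$ is a linear vector field tangent to $\mathbb R^{n-2}$. Indeed, a change of the constant metric $g$ is induced by a linear map preserving $\mathbb R^{n-2}$.

The first term gives $Y=-\frac2{\beta r}dr$, whose flux is $-4\pi$. The second gives $Y=-d^*dX^\flat$. Since $dX^\flat$ is independent of $t$, its flux is the integral of an exact form around a circle, which is zero. This proves (D). ∎

*Proof of Theorem 1.4.* By Lemma 2.3(A),
$$-\varepsilon_j^{-1}\mathrm{Ein}(g_j)=\varepsilon_j^{-1}\big(\mathrm{Ein}(\mathcal C_{\varepsilon_j}(g_j))-\mathrm{Ein}(g_j)\big)\longrightarrow\mathrm{Ein}'_{g_0}k_{g_0}\quad\text{in }\mathcal Y .$$
Let $V$ be any smooth vector field. By Proposition 4.1 with $\varepsilon=0$, the left side pairs to zero with $L_Vg_j$. Also $L_Vg_j\to L_Vg_0$ in $C^0_{\delta-1}$, and $r^{2\delta-3}$ is integrable. Passing to the limit and applying Proposition 4.2 gives
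$$0=\int\langle\mathrm{Ein}'_{g_0}k_{g_0},L_Vg_0\rangle=-4\pi\int_\Sigma\operatorname{div}_\Sigma V .$$
So $\Sigma$ is minimal. ∎

*Proof of Corollaries 1.5 and 1.6.* Suppose $\lambda\neq0$ and $h\in\mathcal K$. The linearized scalar curvature equation gives $\nabla^*\nabla\operatorname{tr}h=\lambda\operatorname{tr}h$. Hence $\operatorname{tr}h=0$, using Lichnerowicz's bound $\lambda_1\geq\frac n{n-1}\lambda$ when $\lambda>0$. So $h$ is a trace-free, divergence-free solution of $(\nabla^*\nabla-2\mathring R)h=0$.

By Koiso's theorem [Bes, §12.H], there is no non-zero solution when the sectional curvature is negative and $n\geq3$. There is none on the unit sphere either, where the operator is $\nabla^*\nabla+2$.

If the curvature is negative and $\Sigma$ is totally geodesic, then $J$ is positive definite. This proves the first part of Corollary 1.5.

By Selberg's lemma, a closed hyperbolic orbifold is $M/G$ for a closed hyperbolic manifold $M$ and a finite group $G$. The preimage of the singular locus is totally geodesic. The $G$-invariant metrics $\mathbf g_\beta$ descend to the quotient with angle $2\pi\beta/k$.

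For Corollary 1.6, let $\Sigma$ be a minimal hypersurface of the equator $S^{n-1}\subset S^n$, and let $G$ be generated by the reflection in the equator. Invariant normal fields are tangent to $S^{n-1}$. So it suffices that all Jacobi fields of $\Sigma$ in $S^{n-1}$ come from rotations. This is clear for a great sphere.

For the Clifford hypersurface $S^p\times S^q$, put $m=p+q$. The Jacobi operator is $\nabla^*\nabla-2m$. The eigenvalues of the two factors are $j(j+p-1)m/p$ and $l(l+q-1)m/q$. They sum to $2m$ only when $j=l=1$, and the corresponding fields are induced by rotations.

For Lawson's embedded surface $\xi_{\mathsf g,1}\subset S^3$ of genus $\mathsf g\ge2$, Kapouleas and Wiygul [KW] proved that the nullity is $6$ and that every Jacobi field comes from a rotation. Each of these surfaces lies in an equatorial $S^3$ and bounds a handlebody there, so it is unknotted in $S^4$. ∎

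## References

[AL] M. Atiyah and C. LeBrun, *Curvature, cones and characteristic numbers*, Math. Proc. Cambridge Philos. Soc. 155 (2013).

[Ang] S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

[Ban] *Deformations of $\mathbb Z/2\mathbb Z$-harmonic 1-forms via the Banach implicit function theorem*, arXiv:2612.10440.

[Bes] A. Besse, *Einstein Manifolds*, Springer, 1987.

[BL] K. Broder and R. Lafuente, *$T^2$-invariant Einstein metrics on closed 4-manifolds*, arXiv:2610.18219.

[Bre] S. Brendle, *Ricci flat Kähler metrics with edge singularities*, Int. Math. Res. Not. (2013).

[DeT] D. DeTurck, *Existence of metrics with prescribed Ricci curvature: local theory*, Invent. Math. 65 (1981).

[DL] X. Dong and A. Lewkowycz, *Entropy, extremality, Euclidean variations, and the equations of motion*, arXiv:1705.08453.

[Don12] S. Donaldson, *Kähler metrics with cone singularities along a divisor*, arXiv:1102.1196.

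[Don21] S. Donaldson, *Deformations of multivalued harmonic functions*, Q. J. Math. 72 (2021).

[Dong] X. Dong, *The gravity dual of Rényi entropy*, arXiv:1601.06788.

[FP] J. Fine and B. Premoselli, *Examples of compact Einstein four-manifolds with negative curvature*, J. Amer. Math. Soc. 33 (2020).

[HJ] U. Hamenstädt and F. Jäckel, *Negatively curved Einstein metrics on Gromov–Thurston manifolds*, preprint, 2024.

[HK] C. Hodgson and S. Kerckhoff, *Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery*, J. Differential Geom. 48 (1998).

[JMR] T. Jeffres, R. Mazzeo and Y. Rubinstein, *Kähler–Einstein metrics with edge singularities*, Ann. of Math. 183 (2016).

[KW] N. Kapouleas and D. Wiygul, *The index and nullity of the Lawson surfaces $\xi_{g,1}$*, arXiv:1904.05812.

[Lan] D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).

[LM] A. Lewkowycz and J. Maldacena, *Generalized gravitational entropy*, J. High Energy Phys. 08 (2013), 090.

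[Maz] R. Mazzeo, *Flexibility of singular Einstein metrics*, Astérisque 321 (2008).

[Mon] G. Montcouquiol, *Déformations Einstein infinitésimales de cônes-variétés hyperboliques*, arXiv:math/0603514.

[MP] R. Mazzeo and G. Parker, *Nonproduct minimal submanifolds with cylindrical tangent cones*, arXiv:2610.20862.

[Ozu] T. Ozuch, *Positive Einstein metrics on infinitely many four-manifolds*, arXiv:2610.08052.

[Par23] G. Parker, *Deformations of $\mathbb Z_2$-harmonic spinors on 3-manifolds*, arXiv:2301.06245.

[Par24] G. Parker, *Gluing $\mathbb Z_2$-harmonic spinors and Seiberg–Witten monopoles on 3-manifolds*, arXiv:2402.03682.

[PR] F. Pacard and M. Ritoré, *From constant mean curvature hypersurfaces to the gradient theory of phase transitions*, J. Differential Geom. 64 (2003).

[Tak] R. Takahashi, *The moduli space of $S^1$-type zero loci for $\mathbb Z/2$-harmonic spinors in dimension 3*, arXiv:1503.00767.

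[Tay] M. Taylor, *Partial Differential Equations III: Nonlinear Equations*, Springer.
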